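\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}[prop]{Theorem}
\newtheorem{lemma}[prop]{Lemma}
\newtheorem{kor}[prop]{Corollary}
\newtheorem{definition}[prop]{Definition}

\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Bun}{Bun}\DeclareMathOperator{\Coh}{Coh}
\DeclareMathOperator{\Av}{Av}\DeclareMathOperator{\Eig}{Eig}
\DeclareMathOperator{\Sym}{Sym}\DeclareMathOperator{\Four}{Four}
\DeclareMathOperator{\CT}{CT}\DeclareMathOperator{\IC}{IC}
\def\GL{\mathsf{GL}}\def\Ql{\overline{\mathbb Q}_\ell}\def\bD{\mathbb D}
\def\RG{\mathbf R\Gamma}\def\Nt{\widetilde{\mathcal N}}
\def\cB{\mathcal B}\def\cC{\mathcal C}\def\cE{\mathcal E}\def\cF{\mathcal F}
\def\cG{\mathcal G}\def\cH{\mathcal H}\def\cJ{\mathcal J}\def\cL{\mathcal L}
\def\cM{\mathcal M}\def\cO{\mathcal O}\def\cT{\mathcal T}\def\fg{\mathfrak g}
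\def\sA{\mathsf A}\def\sE{\mathsf E}\def\sF{\mathsf F}\def\sG{\mathsf G}
\def\sK{\mathsf K}\def\sP{\mathsf P}\def\se{\mathsf e}
\def\ext{\mathit{ext}}\def\quot{\mathit{quot}}\def\pr{\mathit{pr}}
\def\pH{{}^p\!H}\def\pD{{}^p\!D}
\newcommand{\pf}{\noindent{\bf Proof: }}
\newcommand{\done}[1]{\hfill$\square_{\textrm{\tiny #1}}$\medskip}

\begin{document}

\title[Eigensheaves with unipotent ramification]{Hecke eigensheaves on parabolic bundles for local systems with arbitrary unipotent ramification}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\sE$ be an irreducible $\ell$-adic local system of rank $n$ with unipotent ramification on a curve in positive characteristic. We determine all perverse Hecke eigensheaves for $\sE$ on the stack of parabolic bundles. They form the category of modules over the fibre of the noncommutative Springer resolution at the local monodromy of $\sE$. The rank, the genus, the characteristic and the Jordan types are arbitrary. For indecomposable ramification there is exactly one irreducible eigensheaf, and it is an eigensheaf for the Iwahori--Hecke algebra. This special case extends a theorem of Heinloth from $n\leq 3$ to all $n$.
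\end{abstract}
\maketitle
\tableofcontents

\section*{Introduction}

We begin with the setting of our main result, Theorem \ref{main}. Let $C$ be a smooth projective curve in positive characteristic. For an irreducible $\ell$-adic local system $\sE$ of rank $n$ on $C$, Laumon \cite{La1} proposed a construction of a Hecke eigensheaf on $\Bun_n$. Frenkel, Gaitsgory and Vilonen \cite{FGV2}, \cite{Ga2} proved that it works.

Suppose that $\sE$ is only defined on $U=C-S$, with unipotent monodromy around the finite set $S$. Then $\Bun_n$ has to be replaced by the stack $\Bun_{n,S}$ of bundles with full flags at $S$. Modifications at points of $U$ define a functor $H:D(\Bun_{n,S})\to D(U\times\Bun_{n,S})$. An {\em eigensheaf} is a perverse sheaf $\sF$ with an isomorphism $H\sF\cong\sE\boxtimes\sF$ whose square is $S_2$-equivariant. Over a finite field, Drinfeld \cite{Dr} found such a sheaf for $n=2$. Heinloth \cite[Theorem 2.5]{He} found one for $n\leq3$, provided that every local monodromy is a single Jordan block, and proved that it is an eigensheaf for the Iwahori--Hecke algebra.

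For other Jordan types the automorphic representation has several independent Iwahori-fixed vectors, so one should ask for the whole category $\Eig_\sE$ of eigensheaves. Let $u=(u_p)_{p\in S}$ be the logarithms of the local monodromies, and let $\lambda_{p,1},\lambda_{p,2},\dots$ be the sizes of the Jordan blocks of $u_p$. In Section \ref{local} we recall a finite-dimensional algebra $R_u$, the fibre at $u$ of the noncommutative Springer resolution.

\medskip
\noindent{\bf Theorem \ref{main}.} {\em Let $\sE$ be any irreducible local system of rank $n$ on $C-S$ with unipotent ramification. Then $\Eig_\sE$ is equivalent to the category of finite-dimensional $R_u$-modules. There are exactly
$$\prod_{p\in S}\frac{n!}{\lambda_{p,1}!\,\lambda_{p,2}!\cdots}$$
irreducible eigensheaves. They are cuspidal, and irreducible on every component of $\Bun_{n,S}$.}
\medskip

Thus Heinloth's hypothesis on the Jordan blocks is exactly the condition for uniqueness. Under this hypothesis we obtain all the eigenproperties of \cite[Theorem 2.5(3)]{He} for every $n$ (Theorem \ref{steinberg}). The local system need not be defined over a finite field, and Lafforgue's theorem is not used.

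A description of tamely ramified eigensheaves by coherent sheaves on derived Springer fibres was predicted for $D$-modules by Frenkel and Gaitsgory, see \cite[\S9]{Fr}. Our theorem is an $\ell$-adic form of this prediction for the abelian categories. A local counterpart for Kac--Moody modules is due to Bezrukavnikov and Lin \cite{BL}. The closest global results concern existence. F{\ae}rgeman \cite{Fa} constructs coherent eigen-$D$-modules in characteristic $0$. In positive characteristic and genus at least $2$, the preprints \cite{OA1}, \cite{OA2} construct a nonzero perverse eigensheaf for Zariski dense parameters. The first treats simply connected groups and one point with regular unipotent monodromy, under hypotheses on the characteristic. The second treats $\mathsf{SL}_n$ in characteristic $>n$ with at least two points.

We do not prove an equivalence of derived categories. Nor do we prove the cleanness assertion \cite[Theorem 2.5(1)]{He} for $n>3$, since our construction avoids it.

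The idea is to work first with a Whittaker condition at $S$ in place of the flags. Then all sections occurring in Laumon's diagram have a prescribed nonzero value at $S$. Hence the diagram consists of equivalences, and the Hecke functors are exact. At this level there is a unique irreducible eigensheaf. We pass to $\Bun_{n,S}$ by convolution with tilting sheaves on the affine flag variety, and compute the result with the equivalences of Arkhipov and Bezrukavnikov \cite{AB}, \cite{Be}.

Several ideas are taken from \cite{FGV2} and \cite{Ga2}: the comparison of Euler characteristics, the quotient by degenerate sheaves, and the use of symmetric groups to prove that averaging functors are exact. Exactness of the first Whittaker coefficient plays a similar role in \cite{FR}.

The article is organized as follows. Section \ref{local} contains the local theory and the precise statements. Section \ref{expansion} treats Fourier expansions and Section \ref{laumon} Laumon's construction. In Section \ref{vanishing} we prove a vanishing theorem in all ranks. We deduce in Section \ref{abelian} that eigensheaves form an abelian category. This category is determined in Section \ref{whittaker} for the Whittaker level and in Section \ref{iwahori} for $\Bun_{n,S}$. The last section returns to indecomposable ramification.

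\setcounter{section}{-1}
\section{Conventions and preliminary remarks}

\subsection{The curve and the local system}
The field $k$ is algebraically closed of positive characteristic different from $\ell$. The curve $C/k$ is smooth, projective and connected, $S\subset C(k)$ is finite and nonempty, and $U=C-S$. The line bundle $\omega:=\Omega_C(S)$ is trivialized along $S$ by the residues.

For a stack $X$, the objects of $D(X)$ are the $\Ql$-complexes which are bounded and constructible on each quasi-compact open substack. Functors are derived, exactness refers to the perverse $t$-structure, and Tate twists are dropped. We fix an Artin--Schreier sheaf and write $\se(f)$ for its pull-back by a function $f$. The letter $Y$ denotes a scheme of finite type serving as a parameter space.

Throughout, $\sE$ is an irreducible local system of rank $n\geq2$ on $U$ with unipotent ramification, and $\mathbf 1_r$ is the trivial local system of rank $r$. By irreducibility:
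\begin{equation}\label{schur}
\parbox{0.85\textwidth}{on perverse sheaves, $\sF\mapsto\sE[1]\boxtimes\sF$ is fully faithful, and its image is closed under subquotients.}
\end{equation}

\subsection{Level structures and Hecke functors}
Let $\cB_r=\coprod_\delta\cB_r^\delta$ be the stack of bundles $V$ of rank $r$ and degree $\delta$ with a basis $e_1,\dots,e_r$ of the fibre at each $p\in S$. Let $B\subset\GL_r$ be the upper triangular group and $N$ its unipotent radical. Then $\Bun_{r,S}=\cB_r/B^S$. Let $\psi:N^S\to\mathbb A^1$ be the sum of the entries just above the diagonal. The $(N^S,\se(\psi))$-equivariant complexes form a full subcategory $D^\psi(Y\times\cB_r)$, closed under truncations and perverse subquotients.

A representation $\rho$ of $\GL_r$ defines a Hecke functor $H_\rho:D(Y\times\cB_r)\to D(Y\times U\times\cB_r)$, and likewise on $D^\psi$ and on $\Bun_{r,S}$. For the standard representation it is
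$$(H\sF)_{(x,V)}=\RG\big(\{V'\supset V\mid V'/V\cong k(x)\},\sF\big)[r-1].$$
The dual representation gives $H^-$, defined by subsheaves $V'\subset V$. The functors $H[1]$ and $H^-[1]$ commute with Verdier duality, and their values are locally acyclic over $U$. Their $d$-fold iterates are $S_d$-equivariant. On the diagonal the sign component vanishes for $d>r$, and for $d=r$ it is the twist by $\cO(\pm x)$ \cite[\S1]{Ga2}.

\begin{definition}
An {\em eigencomplex} is a complex $\sF$ on $\cB_n$ or $\Bun_{n,S}$ with an isomorphism $\alpha:H\sF\to\sE\boxtimes\sF$ such that the induced map $HH\sF\to\sE\boxtimes\sE\boxtimes\sF$ is $S_2$-equivariant. Morphisms have to commute with $\alpha$. An {\em eigensheaf} is a perverse eigencomplex. We write $\Eig_\sE$ and $\Eig_\sE^\psi$ for the categories of eigensheaves in $D(\Bun_{n,S})$ and in $D^\psi(\cB_n)$.
\end{definition}

By Schur--Weyl duality and the invertibility of $H_{\det}$, the map $\alpha$ induces isomorphisms $H_\rho\sF\cong\rho(\sE)\boxtimes\sF$ for all $\rho$. They are compatible with tensor products and with permutations of points (see \cite[\S1]{FGV2}, \cite{Ga3}). So we could equally use $H^-$ and $\sE^\vee$ in the definition. For $\rho=\det$ we see that the component $\sF^\delta$ determines $\sF^{\delta\pm n}$, compatibly with $\alpha$. Hence it suffices to give $\sF^\delta$ and $\alpha$ for $\delta$ in a half-line. We call this {\em periodicity}.

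\subsection{Averaging functors}\label{averaging}
Let $\cL^d_\sE$ be Laumon's perverse sheaf on the stack $\Coh^d_0$ of torsion sheaves of length $d$ on $U$ \cite{La1}. It is defined for every local system and is irreducible for an irreducible one. Put
$$(\Av^d_\sE\sF)_V=\RG_c\big(\{V'\subset V\mid V/V'\in\Coh_0^d\},\ \sF\otimes\cL^d_\sE\big)[d(r-1)].$$
Then $\Av^1_\sE=\pr_!(\sE\otimes H^-)$ and $\Av^d_\sE=((\Av^1_\sE)^d)^{S_d}$ \cite[\S1]{Ga2}. Thus averaging functors commute with one another, and $\Av_\sE^{d+d'}$ is a direct summand of $\Av_\sE^{d'}\Av_\sE^d$. For an eigencomplex,
\begin{equation}\label{summand}
\Av^d_\sE\sF\cong\sF\otimes\Sym^d\RG_c(U,\sE\otimes\sE^\vee)\quad\text{has the direct summand }\sF[-2d].
\end{equation}
The sheaf $\cL^d_{\mathbf 1_n}$ is the sum, over $d_1+\dots+d_n=d$, of the direct images of the constant sheaves on the stacks of filtered torsion sheaves with subquotients of lengths $d_i$. So $\Av^d_{\mathbf 1_n}=\bigoplus\Av^{d_1}_{\mathbf 1_1}\cdots\Av^{d_n}_{\mathbf 1_1}$.

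\subsection{Fourier transform for generalized vector bundles}
Let $E_0\to E_1$ be a map of vector bundles. Put $\mathbb V=[E_1/E_0]$ and $\mathbb V^\vee=\ker(E_1^\vee\to E_0^\vee)$. For $\xi\in\mathbb V^\vee$ lying over $x$ set
$$\Four(\sK)_\xi=\RG_c(\mathbb V_x,\sK\otimes\se(\xi))[\operatorname{rk}E_1-\operatorname{rk}E_0].$$
Pull-back identifies $D(\mathbb V)$ with the $E_0$-invariant complexes on $E_1$. The transform of \cite{La2} takes these to the complexes supported on $\mathbb V^\vee$. Hence $\Four$ is an exact equivalence and satisfies Plancherel's formula. Up to shift, it exchanges pull-back by a linear map with $!$-direct image by the transpose.

\subsection{A lemma on Euler characteristics}
A perverse sheaf vanishes if all its stalks have Euler characteristic $0$. We will combine this remark with the following lemma.

\begin{lemma}\label{euler}
Let $f:X\to\Coh^d_0$ be a map from a scheme of finite type and let $\sG\in D(X)$. Then $\chi_c(X,\sG\otimes f^*\cL^d_\sE)=\chi_c(X,\sG\otimes f^*\cL^d_{\mathbf 1_n})$.
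\end{lemma}
\pf The Springer description of $\cL^d_\sE$ and the projection formula give
$$\RG_c(X,\sG\otimes f^*\cL^d_\sE)=\RG_c(U^d,\sG'\otimes\sE^{\boxtimes d})^{S_d},$$
where $\sG'$ is $S_d$-equivariant and independent of $\sE$. This is the cohomology of the complex $\sK_\sE=(\mathit{sym}_!(\sG'\otimes\sE^{\boxtimes d}))^{S_d}$ on $C^{(d)}$.

Over the strict localization of $C$ at any point, $\sE$ is an iterated extension of constant sheaves on the preimage of $U$. So on every strict localization of $C^{(d)}$ the complexes $\sK_\sE$ and $\sK_{\mathbf 1_n}$ have the same class in the Grothendieck group. In particular they have the same ranks and the same Brauer characters of inertia groups. By Deligne's theorem \cite[\S2]{Il}, two such complexes on a proper variety have the same Euler characteristic. \done{Lemma}

\section{The local algebra and the main theorem}\label{local}

\subsection{The Iwahori--Whittaker category}
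Let $LG$ be the product of the loop groups of $\GL_n$ at the points of $S$. Let $I\supset I^+\supset K_1$ be the preimages of $B^S\supset N^S\supset 1$ in the group of arcs. On $LG/I$ we have the monoidal category $\cH$ of $I$-equivariant complexes, with its objects $j_{w!}$, $j_{w*}$, $\IC_w$. It acts on the right on the category $\cM$ of Iwahori--Whittaker complexes for $(I^+,\psi)$. All supports are finite-dimensional.

On the dual side, over $\Ql$, let $\check G=\GL_n^S$, with Lie algebra $\fg$ and Springer map $\mu:\Nt\to\fg$. We use three known results.

\begin{itemize}
\item[(L1)] \cite{AB} The perverse sheaves in $\cM$ form a highest weight category whose derived category is $\cM$. Let $\Delta_0$ be the standard object supported on the finite flag variety. The functor $\Delta_0\star-$ is exact and kills $\IC_s$ for the finite simple reflections $s$. The standard and costandard objects are the $\Delta_0\star j_{w!}$ and the $\Delta_0\star j_{w*}$.
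\item[(L2)] \cite{Ga1}, \cite{AB} Nearby cycles define a central functor $\rho\mapsto Z_\rho$ from representations of $\check G$ to $\cH$, with unipotent monodromy. Convolution with $Z_\rho$ is exact on $\cH$, and $\Delta_0\star Z_\rho$ is tilting.
\item[(L3)] \cite{AB}, \cite[Theorems 1 and 2]{Be} There is an equivalence $\cM\cong D^b\Coh^{\check G}(\Nt)$. It takes $\Delta_0$ to $\cO$, the functor $-\star Z_\rho$ to $-\otimes\rho$, and the logarithm of monodromy to the tautological nilpotent endomorphism. It is an equivalence of module categories for a monoidal equivalence $\cH\cong D^b\Coh^{\check G}(\Nt\times^L_\fg\Nt)$.
\end{itemize}

We identify the two sides of (L3). The non-equivariant morphisms are then
$$\Hom_{\Nt}(M,M')=\bigoplus_{\rho\text{ irreducible}}\Hom_\cM(M\star Z_\rho,M')\otimes\rho.$$

\begin{lemma}
If $M,M'\in\cM$ are tilting, then $\Hom_{\Nt}(M,M'[i])=0$ for $i\neq0$.
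\end{lemma}
\pf It suffices to show that $M\star Z_\rho$ has a standard filtration. By (L2) the perverse sheaf $\Delta_0\star j_{w!}\star Z_\rho\cong(\Delta_0\star Z_\rho)\star j_{w!}$ is an iterated extension of objects $\Delta_0\star j_{y!}\star j_{w!}$. Each $j_{y!}\star j_{w!}$ is an iterated extension of objects $j_{z!}[-i]$ with $i\geq0$. So our perverse sheaf has no higher extensions to costandard objects, and therefore has a standard filtration. \done{Lemma}

\subsection{The algebra $R_u$}
Finitely many powers of an ample line bundle generate $D^b\Coh(\Nt)$ as a thick subcategory. By (L1) each of them is a finite complex of tilting objects. So we can fix a tilting object $\cE\in\cM$ which generates $D^b\Coh(\Nt)$. Put $R:=\End_{\Nt}(\cE)$. This is a finite $\cO(\fg)$-algebra, and $\mathbf R\!\Hom(\cE,-)$ identifies $D^b\Coh(\Nt)$ with the bounded derived category of finitely generated right $R$-modules \cite[Theorem 7.6]{HV}. By the lemma, the Morita class of $R$ does not depend on $\cE$. We take this as the definition of the noncommutative Springer resolution, which goes back to \cite{BM}.

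Choose bases of the nearby fibres of $\sE$ at the points of $S$. The logarithms of the monodromies then form a nilpotent element $u=(u_p)\in\fg$, with maximal ideal $\mathfrak m_u\subset\cO(\fg)$. Put $R_u:=R/\mathfrak m_uR$. Other conventions replace $u_p$ by its negative or its transpose, which are conjugate to $u_p$.

\begin{lemma}\label{count}
The algebra $R_u$ has $\prod_p n!/\prod_i\lambda_{p,i}!$ simple modules. If all $u_p$ are regular, it is a matrix algebra.
\end{lemma}
\pf The derived equivalence respects supports in $\fg$. So the number of simple modules is the rank of the Grothendieck group of coherent sheaves on $\mu^{-1}(u)$. This projective variety is paved by the stated number of affine spaces \cite{Sp}.

Over the regular orbit $\mu$ is an isomorphism, and the cohomology sheaves of $\cE$ are locally free by equivariance. They live in a single degree because $\mu_*\mathcal End(\cE)=R$ does. \done{Lemma}

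\subsection{Statement of the results}
\begin{thm}\label{main}
Let $\sE$ be an irreducible local system of rank $n$ on $U$ with unipotent ramification.
\begin{enumerate}
\item Eigencomplexes on $\Bun_{n,S}$ are cuspidal, and their perverse cohomology sheaves are eigensheaves. Restriction to any component of $\Bun_{n,S}$ identifies $\Eig_\sE$ with a full subcategory of perverse sheaves which is closed under subquotients.
\item $\Eig_\sE$ is equivalent to the category of finite-dimensional right $R_u$-modules. In particular it has $\prod_p n!/\prod_i\lambda_{p,i}!$ simple objects.
\end{enumerate}
\end{thm}

\begin{thm}\label{steinberg}
Assume in addition that the ramification is indecomposable, i.e.\ all $u_p$ are regular. Then every eigensheaf on $\Bun_{n,S}$ is a direct sum of copies of one eigensheaf $\sA_\sE$, which is irreducible on each component. We have $\sA_\sE\star\IC_w\cong\sA_\sE$ if $w$ has length $0$, and $\sA_\sE\star\IC_w=0$ otherwise. For the operators of \cite[\S2.6]{He} we have, up to the normalizing shifts,
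$$H^{\underline1}\sA_\sE\cong\sA_\sE\boxtimes\overline{\cL}{}^1_\sE,\qquad H^{\underline\epsilon}\sA_\sE=0\ \text{ for }\underline0<\underline\epsilon<\underline1,\qquad H^1_C\sA_\sE\cong\sA_\sE\boxtimes R^0j_*\sE,$$
where $j:U\to C$ is the inclusion.
\end{thm}

\subsection{Passing between the two levels}
Let $X$ be the ind-stack of pairs $(V,V')\in\cB_n\times\Bun_{n,S}$ with an isomorphism over $U$, and let $q_1,q_2$ be the projections. An object $M\in\cM$ defines a complex $\widetilde M$ on $X$ through the relative position. With $b=\dim B^S$ put
$$\sG\star M:=q_{2,!}(q_1^*\sG\otimes\widetilde M)[b],\qquad \sF^M:=q_{1,!}(\widetilde{\bD M}\otimes q_2^*\sF)[b]$$
for $\sG\in D^\psi(\cB_n)$ and $\sF\in D(\Bun_{n,S})$. The sign of the character in the definition of $\cM$ is chosen so that $\sF^M\in D^\psi(\cB_n)$. The category $\cH$ acts on $D(\Bun_{n,S})$ by convolution. All these functors allow parameters and commute with the Hecke functors on $U$. So they preserve eigencomplexes.

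\begin{lemma}\label{levels}
\begin{enumerate}
\item The functor $-\star M$ is left adjoint to $(-)^M$.
\item If $M$ is tilting, then $(-)^M$ is exact.
\item An eigencomplex $\sF$ on $\Bun_{n,S}$ carries natural isomorphisms $\sF\star Z_\rho\cong\sF\otimes\rho$. They are compatible with tensor products and take the logarithm of monodromy to $\rho(u)$. For $K\in\cH$, those of $\sF\star K$ are obtained from those of $\sF$ by centrality.
\end{enumerate}
\end{lemma}
\pf The map $q_2$ is a locally trivial fibration, and $\widetilde M$ is locally pulled back from the fibre. The map $q_1$ is ind-proper. This gives (1).

If $\sF$ is perverse, so is $\widetilde{\bD M}\otimes q_2^*\sF[b]$. On each stratum of fixed relative position $q_1$ is affine. By Artin's theorem, a standard filtration of $\bD M$ gives left exactness and a costandard filtration gives right exactness. This is (2).

The K\"unneth formula and proper base change identify the nearby cycles of $H_\rho\sF$ at $p$ with the convolution of $\sF$ and the central sheaf at $p$. The monoidal and central structures of \cite{Ga1} are defined by the same two isomorphisms. So (3) follows by taking nearby cycles of $H_\rho\sF\cong\rho(\sE)\boxtimes\sF$. \done{Lemma}

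\noindent{\bf Remark:} The last argument shows that the eigenvalue of any nonzero eigencomplex on $\Bun_{n,S}$ has unipotent ramification. So this hypothesis of Theorem \ref{main} is necessary.

\section{Fourier expansion with a Whittaker condition at $S$}\label{expansion}

\subsection{The fundamental diagram}
Let $\cC_r\supset\cB_r$ be the stack of coherent sheaves of generic rank $r$ which are locally free near $S$, with bases of the fibres at $S$. For $L\in\cB_1$ put
$$\Hom_r(L):=\langle(\cF,s)\mid\cF\in\cC_r,\ s:L\to\cF,\ s(p)=e_1\text{ for all }p\in S\rangle,$$
and let $\pi:\Hom_r(L)\to\cC_r$ be the projection. Since $S\neq\emptyset$, every such $s$ is injective.

\begin{lemma}\label{step}
For $r\geq2$ the Fourier transform over $\cC_{r-1}$ is an exact equivalence
$$D^\psi(Y\times\Hom_r(L))\longrightarrow D^\psi(Y\times\Hom_{r-1}(L\omega^{-1})).$$
Here $L$ may vary over $Y$.
\end{lemma}
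\pf Put $\cF'=\cF/L$. Then $\Hom_r(L)$ classifies extensions of $\cF'\in\cC_{r-1}$ by $L$ with a splitting over $S$. This is the generalized vector bundle of extensions of $\cF'$ by $L(-S)$. By Serre duality its dual classifies maps $\xi:L\omega^{-1}\to\cF'$.

The group $N^S$ is the semidirect product of the corresponding group for $\GL_{r-1}$, which acts linearly, and of the first rows. The first rows form the group $\Hom(\cF',L|_S)$. It acts by translations through the boundary map, whose transpose is $\xi\mapsto\xi|_S$. So equivariance for the first rows says that the transform is supported where $\xi(p)$ is the first basis vector of $\cF'$ for all $p$. (This fixes our sign in Serre duality.) \done{Lemma}

\subsection{Whittaker coefficients}
Put $L_i=L\omega^{1-i}$. Let $\Hom^\circ_r(L)=\pi^{-1}(\cB_r)$. Call a bundle $V$ {\em good} for $L$ if $H^1(C,L^{-1}V(-S))=0$. If $\deg V=d+\sum\deg L_i$, then
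$$m:=\chi(L^{-1}V(-S))=d+m_0,$$
where $m_0$ does not depend on $L$ or $d$. Over the good locus $\pi$ is an affine bundle of rank $m$. Any quasi-compact substack is good once $\deg L\ll0$.

For $\underline d=(d_1\leq\dots\leq d_r)$ let $U^{\underline d}$ be the variety of chains $D=(D_1\leq\dots\leq D_r)$ of effective divisors on $U$ of degrees $d_i$. Let $\cJ_D$ classify bundles $V\in\cB_r$ with a full flag of subbundles and isomorphisms $\mathrm{gr}_iV\cong L_i(D_i)$, all compatible with the bases at $S$. The extension classes of neighbouring subquotients, pushed to $H^1(C,\Omega)=k$ and added, give a function $\ext$ on $\cJ_D$. Define $W_{\underline d}:D^\psi(Y\times\Hom^\circ_r(L))\to D(Y\times U^{\underline d})$ and $c_L:D^\psi(Y\times\cB_r)\to D(Y)$ by
$$(W_{\underline d}\sK)_D=\RG_c(\cJ_D,\sK\otimes\se(\ext))[\dim\cJ_D],\qquad c_L=W_{\underline0}\circ\pi^*.$$
At each $x\in U$ the multiplicities of $D_r,\dots,D_1$ form a dominant weight. Let $H_D$ be the product of the corresponding Hecke functors at these points.

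\begin{prop}\label{fourier}
\begin{enumerate}
\item A complex $\sK$ is zero, resp.\ lies in $\pD^{\leq0}$, if and only if all $W_{\underline d}\sK$ do. The functor $W_{(0,\dots,0,d)}$ is exact.
\item For $\sF\in D^\psi(Y\times\cB_r)$ we have $(W_{\underline d}\pi^*\sF)_D\cong c_L(H_D\sF)$.
\end{enumerate}
\end{prop}
\pf (1) Both conditions can be tested by $*$-restriction to strata. Stratify by the degree $d_1$ of the zero divisor $D_1$ of $s$. Over $Y\times U^{(d_1)}\times\cB_{r-1}$, Lemma \ref{step} identifies the complexes on such a stratum with those on $\Hom^\circ_{r-1}(L_2(D_1))$. Repeating this we arrive at the functors $W_{\underline d}$. For $(0,\dots,0,d)$ only open strata are used.

(2) The complex $c_L(H_D\sF)$ is the cohomology of the stack of pairs $J\subset V$ with $J\in\cJ_0$. Saturating the flag of $J$ gives a flag of $V$ with subquotients $L_i(D_i')$. For fixed $V$ with its flag, the possible $J$ form a product of intersections of semi-infinite orbits with Schubert varieties in affine Grassmannians. The coefficients are the intersection complexes twisted by $\se(\ext)$. By the geometric Casselman--Shalika formula \cite[Theorem 1]{FGV1}, their cohomology vanishes unless $D'=D$. For $D'=D$ the intersection is a single point of the open orbit. It contributes the shift $\sum_{i<j}(d_j-d_i)=\dim\cJ_D-\dim\cJ_0$. \done{Proposition}

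\begin{kor}\label{exact}
The functors $H[1]$ and $H^-[1]$ are exact on $D^\psi(Y\times\cB_r)$. So are $H_x$ and $H^-_x$ for $x\in U$.
\end{kor}
\pf Passing to dual bundles exchanges $H$ and $H^-$. By Verdier duality it therefore suffices to show that $H[1]$ is right exact. Let $\sF\in\pD^{\leq0}$. The question is local, so we may assume that $\sF$ is extended by zero from a quasi-compact open substack. Choose $L$ such that all nonzero stalks of $\sF$ and $H\sF$ lie in the good locus.

By the proposition, the condition $\sF\in\pD^{\leq0}$ is equivalent to
$$\dim\Big\{(y,D)\in Y\times U^{\underline d}\ \Big|\ H^{j+m_0+\sum d_i}\big(c_L(H_D\sF_y)\big)\neq0\Big\}\leq-j\quad\text{for all }j,\underline d.$$
By Pieri's rule $H_DH_x=\bigoplus H_{D'}$, where $D'$ runs over the chains obtained by adding $x$ to one $D_i$. The maps $(x,D)\mapsto D'$ are quasi-finite and raise $\sum d_i$ by one. So the inequalities for $\sF$ imply those for $H\sF[1]$. The last assertion follows from local acyclicity over $U$. \done{Corollary}

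\subsection{Cuspidal complexes}
For $r=r'+r''$ with $r',r''>0$, let $\CT:D(Y\times\cB_r)\to D(Y\times\cB_{r'}\times\cB_{r''})$ be $!$-integration over the extensions of $V''$ by $V'(-S)$. Call $\sF$ {\em cuspidal} if all constant terms of all its $\GL_r^S$-translates vanish. A complex on $\Bun_{r,S}$ is cuspidal if its pull-back is.

If $V'\subset V$ and $\Hom(V',V/V'\otimes\omega)=0$, then a constant term of $\sF$ is a shift of the stalk $\sF_V$. So the nonzero stalks of cuspidal complexes lie in the locus where consecutive Harder--Narasimhan slopes differ by at most $\deg\omega$. We call it the {\em bounded locus}. It is contained in a quasi-compact open substack in each degree.

By \cite[\S9]{FGV2} (compare \cite[Proposition 7.2]{He}), for any local system:
\begin{equation}\label{ct}
\parbox{0.85\textwidth}{$\CT\circ\Av^d$ has a filtration whose subquotients are shifts of $(\Av^{d'}\times\Av^{d''})\circ\CT$ with $d'+d''=d$.}
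\end{equation}
The proof stratifies by the length of the modification induced on $V'$. It takes place over $U$, so the level structure plays no role. The same holds for $H$. Thus $H$ and the averaging functors preserve cuspidality.

For $g$ in the loop group of $\GL_r$ at $S$ define $\Phi_g:D(\cB_r)\to D^\psi(\cB_r)$ by translating by $g$ and then averaging over $I^+/(I^+\cap gK_1g^{-1})$ against $\se(\psi)$. These functors commute with $\Av^d_\sE$. If $\sF$ comes from $\Bun_{n,S}$, then $\Phi_g\sF\cong\sF^M$ for some $M\in\cM$.

\begin{prop}\label{orth}
Let $\sF,\sG\in D(\cB^\delta_r)$ with $\sF$ cuspidal. If one of the two is killed by all $\Phi_g$, then $\RG_c(\cB^\delta_r,\sF\otimes\sG)=0$. In particular, a cuspidal complex killed by all $\Phi_g$ is zero.
\end{prop}
\pf Consider $V\in\cB_r$ with an arbitrary full flag of subbundles and nonzero maps $\xi_i:\mathrm{gr}_iV\to\mathrm{gr}_{i+1}V\otimes\omega$. Let $N_V$ be the sheaf of unipotent automorphisms of the flag which are trivial over $S$. The stack of $N_V$-torsors maps to $\cB_r$, and the $\xi_i$ define a function $\xi$ on it. Call $\RG_c(\Bun_{N_V},\sK\otimes\se(\xi))$ a {\em coefficient} of $\sK$.

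{\em Step 1. If all $\Phi_g\sK$ vanish, so do all coefficients of $\sK$.} At $p\in S$ choose a parameter $t$ and a formal basis $v_i$ of $V$ adapted to the flag. Choose $v_i'=a_iv_i$ with $\xi_i(v'_i)=v'_{i+1}\,dt/t$. The valuations of the $a_i$ are nondecreasing, because the $\xi_i$ are regular. The $v_i'$ define $J\in\cB_r$, and $V=Jg$ for some $g$.

By the inequalities on the valuations, $N_V\subset N_J$, and the lower triangular part of $I^+$ lies in $gK_1g^{-1}$. So $\Phi_g$ is an average over upper unipotent matrices only. Hence the coefficient of $\Phi_g\sK$ at $(J,\xi)$ is a shift of the coefficient of $\sK$ at $(V,\xi)$.

{\em Step 2. Unfolding.} Choose $L$ for which the bounded locus in degree $\delta$ is good. We may then replace $\cB^\delta_r$ by $\Hom^\circ_r(L)$. It suffices to prove the vanishing after fixing the saturation $V_1$ of the section.

Plancherel's formula replaces the integral over extensions of $V/V_1$ by $V_1(-S)$ by an integral over maps $\xi_1:V_1\omega^{-1}\to V/V_1$. The locus $\xi_1=0$ contributes nothing, since there the transform of $\sF$ is a constant term. On the complement, fix the saturation $V_2/V_1$ of $\xi_1$ and its position at $S$, and apply Plancherel's formula again. In step $i$ the locus $\xi_i=0$ contributes nothing, since there the transform of $\sF$ is an integral of constant terms along $V_i$. After $r-1$ steps the integrand is the tensor product of a coefficient of $\sF$ and a coefficient of $\sG$. It vanishes by Step 1.

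For the last assertion take for $\sG$ the $!$-direct image from a point. \done{Proposition}

\section{Laumon's construction descends}\label{laumon}

Let $r=n$, and let $\sP_L\in D^\psi(\cB_n)$ be the $!$-direct image of $\se(-\ext)[\dim\cJ_0]$ under $\cJ_0\to\cB_n$.

\begin{prop}\label{descent}
On the good locus, $\Av^d_\sE\sP_L[2d+m_0]$ is an irreducible perverse sheaf or zero. There is a degree $\delta$ such that it is nonzero for all $L$ with $\deg L\ll0$ and $d=\delta-\sum\deg L_i$.
\end{prop}
\pf The map $\quot:\Hom_1(L_n)\to\Coh^d_0$ is a vector bundle of rank $d$. Apply the inverse of Lemma \ref{step} $n-1$ times to $\quot^*\cL^d_\sE[d]$. This gives an irreducible perverse sheaf $\sF_\sE$ on $\Hom_n(L)$. In the same way we get a perverse sheaf $\sF_{\mathbf 1_n}$. Writing out the transforms, we find
$$(\sF_\sE)_{(V,s)}=\RG_c\big(\{J\subset V\},\ \se(-\ext)\otimes\cL_\sE^d(V/J)\big)[nd+\dim\cJ_0],$$
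where $J\in\cJ_0$ has first step $s$. So $\pi_!\sF_\sE=\Av^d_\sE\sP_L[d]$ on $\cB_n$. If $\sF_\sE=\pi^*\sK[m]$ over the good locus, then $\sK=\Av_\sE^d\sP_L[2d+m_0]$ there. Thus we have to prove descent and non-vanishing.

{\em Step 1. $\sF_{\mathbf 1_n}$ is a pull-back from $\cC_n$.} This is a geometric form of the classical recursion for Whittaker functions of Eisenstein series. We omit shifts, which depend only on degrees. For $\sK$ on $\Hom_r(L)$ and $\sG$ on $\cC_{r-1}$ put
\begin{align*}
(\mathbf M\sK)_{(\cF,s)}&=\RG_c\big(\{s(L)\subset\cG\subset\cF\mid\cF/\cG\in\Coh_0\},\ \sK_{(\cG,s)}\big),\\
(\mathbf I\sG)_\cF&=\RG_c\big(\{\iota:\cG\hookrightarrow\cF\},\ \sG_\cG\otimes\se(\pm{\textstyle\sum_p}\iota_p)\big).
\end{align*}
In the second line $\cG\in\cC_{r-1}$ and $\iota(e_j)\equiv e_{j+1}$ modulo $e_1$ at $S$. The number $\iota_p$ is the $e_1$-coordinate of $\iota(e_1)$ at $p$, and the sign is that of Lemma \ref{step}. In both formulas the degree of $\cG$ is fixed. We claim that
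$$\Four^{-1}\mathbf M\cong\mathbf M\Four^{-1},\qquad\Four^{-1}\mathbf M\pi^*\cong\pi^*\mathbf I.$$

For $\cG\subset\cF/L$, restricting extensions to $\cG$ is transposed to the inclusion $\Hom(L\omega^{-1},\cG)\subset\Hom(L\omega^{-1},\cF/L)$. This gives the first formula.

For the second, consider the constant sheaf on $\{\xi:L\omega^{-1}\to\cG\mid\xi|_S=e_1\}$. Its inverse transform is the direct image of an Artin--Schreier sheaf under the boundary map from $\Hom(\cG,L|_S)$. The fibre of the boundary map over the restriction of $\cF$ to $\cG$ consists of the lifts $\iota:\cG\to\cF$. Finally, a map $\iota$ of the prescribed form at $S$ is injective if and only if its composite with $\cF\to\cF/L$ is, because the kernel of the composite is torsion. So $s$ disappears from the formula, and the claim follows.

By \ref{averaging}, $\quot^*\cL^d_{\mathbf 1_n}$ is a direct sum of complexes $\mathbf M^{n-1}\pi^*\Ql$. Hence $\sF_{\mathbf 1_n}$ is a direct sum of complexes $\pi^*\mathbf I^{n-1}\Ql$. The summands are indexed by the degrees $\delta_1,\dots,\delta_n$ of the sheaves of ranks $1,\dots,n$, subject to $\delta_i-\delta_{i-1}\geq\deg L_{n+1-i}$, where $\delta_0=0$.

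{\em Step 2. Descent.} Locally on the good locus, $\pi$ is a vector bundle. The Fourier transform of $\sF_\sE$ along its fibres is perverse. By Lemma \ref{euler} and Step 1, its stalks outside the zero section have Euler characteristic $0$. So it is supported on the zero section, and $\sF_\sE$ descends.

{\em Step 3. Non-vanishing.} For $L=\cO$ and $d=0$ the sheaf $\sF_{\mathbf 1_n}$ is nonzero on $\Hom^\circ_n(L)$. So for some $(\delta_i)$ the complex $\mathbf I^{n-1}\Ql$ is nonzero at a bundle $V$ of degree $\delta=\delta_n$. This complex does not depend on $L$. For $\deg L\ll0$ it occurs in $\sF_{\mathbf 1_n}$, and $V$ is good. Then the perverse sheaf $\sF_{\mathbf 1_n}$ has a stalk of nonzero Euler characteristic over the good locus. By Lemma \ref{euler}, so has $\sF_\sE$. \done{Proposition}

\section{The vanishing theorem for all $n$}\label{vanishing}

\subsection{The top cohomology of $\Av^1_\sE$}
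We work with the perverse sheaves in $D^\psi(\cB_r)$, for $r\leq n$. By Corollary \ref{exact} and since $U$ is affine, $\Av^1_\sE$ has amplitude $[1,2]$. So $T:=\pH^2\Av^1_\sE$ is right exact. Adjunction gives
$$\Hom(T\sF,\sG)=\Hom(H^-\sF[1],\sE^\vee[1]\boxtimes\sG).$$
The unit $\alpha:H^-\sF[1]\to\sE^\vee[1]\boxtimes T\sF$ is surjective. Indeed, by (\ref{schur}) its cokernel comes from a quotient of $T\sF$, and this quotient map is adjoint to $0$.

Perverse subquotients of a locally acyclic perverse sheaf have no vanishing cycles. So for each $x\in U$ we obtain a surjection
$$\alpha_x:H^-_x\twoheadrightarrow T\otimes\sE_x^\vee.$$

A word of length $j$ in $H_x^-$ and $T$ is the functor $\pH^0\pr_!\big((H^-)^j(-)\otimes\sK_1\boxtimes\dots\boxtimes\sK_j\big)$. Here each $\sK_i$ is the skyscraper sheaf at $x$ or $\sE[2]$, and $\alpha_x$ is induced by a map between these kernels. Thus the letters of a word can be permuted, compatibly with $\alpha_x$. The next lemma transfers Nakayama's lemma and Cramer's rule to this situation.

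\begin{lemma}\label{cramer}
Let $\beta:W\to Q$ be either $\alpha_x$ or the induced surjection $H^-_x\otimes\sE_x\to T$. Let $\nu$ be $r$, resp.\ $rn$.
\begin{enumerate}
\item If $QQ\sF=0$, then $Q\sF=0$.
\item $\beta$ is an isomorphism on every object of the form $(\Lambda^\nu Q)\sF$.
\end{enumerate}
\end{lemma}
\pf The functor $W$ is exact, $\Lambda^\nu W$ is invertible, and $\Lambda^{\nu+1}W=0$. Distinguish one of the places of $W^{\nu+1}$ and call it $*$. Let $\varepsilon$ be the antisymmetrizer of the other places. Then $\Lambda^{\nu+1}W=0$ says that
\begin{equation}\label{rule}
\varepsilon=\sum_{i\neq*}\varepsilon\circ(i\,*)\quad\text{on }W^{\nu+1}.
\end{equation}
Put $K=\ker\beta$. By the snake lemma $K$ preserves surjections.

(1) Put $\sG=Q\sF$. The functor $Q$ kills all $W^j\sG$, so $K^\nu\sG=W^\nu\sG$. Hence $K^\nu W\sF\to K^\nu\sG\to(\Lambda^\nu W)\sG$ is surjective. This map applies $\varepsilon$ to the first $\nu$ places and $\beta$ to the last one. By (\ref{rule}) it is a sum of maps, each of which applies $\beta$ to a place occupied by $K$. So it is zero, and $\sG=0$.

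(2) The map $KW^\nu\sF\to K(\Lambda^\nu Q)\sF$ is surjective. It applies $\varepsilon$ and $\beta$ to the last $\nu$ places. By (\ref{rule}) it is a sum of maps which apply $\beta$ to the place occupied by $K$. So it is zero. \done{Lemma}

\begin{prop}\label{top}
\begin{enumerate}
\item If $r<n$, then $T=0$. Hence $\Av^d_\sE[d]$ is exact on $D^\psi(\cB_r)$.
\item If $r=n$ and $T\neq0$, then $\Eig^\psi_\sE\neq0$.
\end{enumerate}
\end{prop}
\pf We have an $S_{r+1}$-equivariant surjection $(H_x^-)^{r+1}\to T^{r+1}\otimes(\sE_x^\vee)^{\otimes(r+1)}$. So the target has no sign component.

(1) For $r<n$ every irreducible representation of $S_{r+1}$ occurs in $(\sE_x^\vee)^{\otimes(r+1)}$. Hence $T^{r+1}=0$, and $T=0$ by Lemma \ref{cramer}(1).

(2) For $r=n$ every irreducible representation except the sign occurs. So $S_{n+1}$ acts trivially on $T^{n+1}$, and therefore $S_j$ acts trivially on $T^j$ for all $j>n$. Choose $\sF$ on a single component with $T\sF\neq0$, and put $\sG_j=T^j\sF$ for $j>n$. These sheaves are nonzero by Lemma \ref{cramer}(1).

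For $Q=T\otimes\sE_x^\vee$ we have $(\Lambda^nQ)(T^{j-n}\sF)=\sG_j\otimes\det\sE_x^\vee$. By Lemma \ref{cramer}(2), the map $\alpha:H^-\sG_j\to\sE^\vee\boxtimes\sG_{j+1}$ is an isomorphism over every $x$. Its square is $S_2$-equivariant, because $S_2$ acts trivially on $T^2\sG_j$. By periodicity the $\sG_j$ extend to an eigensheaf. \done{Proposition}

\subsection{Vanishing}
\begin{prop}\label{vanish}
For $r<n$ and all sufficiently large $d$, the functor $\Av^d_\sE$ is zero on $D(Y\times\cB_r)$. For $r=n$ and all sufficiently large $d$, its values are cuspidal.
\end{prop}
\pf By base change we may ignore $Y$. By (\ref{ct}), vanishing in ranks $<r$ implies that $\Av^d_\sE$ has cuspidal values in rank $r$ for all $d\geq d_1$, with $d_1$ independent of the complex. So we argue by induction, assume this cuspidality for some $r<n$, and prove vanishing in rank $r$. By Proposition \ref{orth}, and since $\Av_\sE^d$ commutes with the $\Phi_g$, it suffices to treat perverse $\sF\in D^\psi(\cB_r)$. Put $\sG=\Av_\sE^{d_1}\sF[d_1]$. This is cuspidal, and perverse by Proposition \ref{top}.

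We first consider trivial local systems, following the method of Godement and Jacquet. The stalk of $\Av^j_{\mathbf 1_1}\sG$ at $V$ is the integral of $\sG_{V'}$ over all maps $V'\to V$ which are the identity at $S$. Both complexes are cuspidal, so only $V'$ and $V$ in the bounded locus matter. For $j$ larger than a fixed $j_0$, these maps form an affine bundle over the stack of such pairs. So the stalk is a shift of the cohomology $\RG_c$ of $\sG$ on a whole component.

For $r\geq2$ this cohomology vanishes by equivariance. For $r=1$ we find that $\Av^j_{\mathbf 1_1}\sG$ is constant on each component. In that case $\Av_\sE^{d_2}$ multiplies it by $\Sym^{d_2}\RG_c(U,\sE)$. This is zero for $d_2>\dim H^1_c(U,\sE)$, because $\RG_c(U,\sE)$ lives in degree $1$.

In either case \ref{averaging} gives $\Av^{d_2}_\sE\Av^d_{\mathbf 1_n}\sG=0$ for $d>nj_0$. By Lemma \ref{euler}, all stalks of $\Av^{d_2}_\sE\Av^d_\sE\sG$ have Euler characteristic $0$. This complex is a shifted perverse sheaf, so it vanishes. A shift of $\Av_\sE^{d_1+d_2+d}\sF$ is a direct summand of it. \done{Proposition}

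\section{The vanishing theorem implies that $\Eig_\sE$ is abelian}\label{abelian}

On $\Bun_{n,S}$ the Hecke functors are not exact. As in \cite{Ga2} we repair this by passing to a quotient. Call $\sF\in D(Y\times\Bun_{n,S})$ {\em degenerate} if $\sF^M=0$ for all $M\in\cM$. It is enough to test tilting $M$. So by Lemma \ref{levels}, degenerate complexes are stable under truncation and perverse subquotients. They are also stable under Hecke and averaging functors. They are stable under Verdier duality, because $q_1$ is ind-proper and $\psi$ is conjugate to $-\psi$.

The quotient $\widetilde D(Y)$ by the degenerate complexes inherits a $t$-structure, whose heart is the Serre quotient \cite[\S2]{Ga2}. For tilting $M$ the functors $(-)^M$ are exact and jointly conservative on it. Hence $H[1]$ is exact on $\widetilde D(Y)$ by Corollary \ref{exact}. We define eigenobjects of $\widetilde D=\widetilde D(\mathrm{pt})$ as before.

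\begin{lemma}\label{lift}
\begin{enumerate}
\item If $\sF$ is cuspidal and $\sG$ is degenerate, then $\Hom(\sF,\sG)=0$. Hence morphisms out of a cuspidal complex are unchanged in the quotient.
\item Eigencomplexes are cuspidal. Every eigenobject of $\widetilde D$ lifts to an eigencomplex which lives in the same range of perverse degrees.
\end{enumerate}
\end{lemma}
\pf (1) On each component, $\Hom(\sF,\sG)$ is dual to $H^0_c(\sF\otimes\bD\sG)$. The direct image of $\sF\otimes\bD\sG$ to $Y\times\mathrm{pt}/B^S$ vanishes by Proposition \ref{orth}.

(2) By (\ref{summand}) and Proposition \ref{vanish}, an eigencomplex is a direct summand of a cuspidal complex. In the same way an eigenobject is a direct summand, in $\widetilde D$, of a cuspidal complex. By (1) the corresponding idempotent lifts, and it cuts out a cuspidal complex $\sF$. Since $H\sF$ and $HH\sF$ are cuspidal, the isomorphism $\alpha$ and its equivariance lift as well.

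Suppose that $\sF$ lies in degrees $\leq a$ in $\widetilde D$. Then $\tau^{>a}\sF$ is degenerate, so the map $\sF\to\tau^{>a}\sF$ is zero. Hence $\tau^{>a}\sF=0$. For the lower bound apply this to $\bD\sF$, which is an eigencomplex for $\sE^\vee$. \done{Lemma}

\begin{prop}\label{heart}
Theorem \ref{main}(1) holds, and all objects of $\Eig_\sE$ have finite length. The same is true for eigencomplexes in $D^\psi(\cB_n)$ and for $\Eig_\sE^\psi$.
\end{prop}
\pf We treat $\Bun_{n,S}$. For $D^\psi(\cB_n)$ the proof is the same, with only the zero object called degenerate.

The truncations of an eigencomplex $\sF$ are eigenobjects of $\widetilde D$. By Lemma \ref{lift}, the truncation triangle lifts to a triangle of eigencomplexes in the same degrees. This has to be the truncation triangle of $\sF$.

Let $\sF,\sG$ be eigensheaves and $f:\sF^\delta\to\sG^\delta$ a morphism. By (\ref{schur}) we have $Hf=\mathrm{id}_\sE\boxtimes f'$ for a unique $f':\sF^{\delta-1}\to\sG^{\delta-1}$. The $n$-th iterate of $f\mapsto f'$ is bijective by periodicity. So $f$ extends uniquely to a morphism of eigensheaves.

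Now let $\sG^\delta\subset\sF^\delta$ be a subobject in the heart of $\widetilde D$. By exactness and (\ref{schur}), $H\sG^\delta=\sE\boxtimes\sG^{\delta-1}$ for a subobject $\sG^{\delta-1}\subset\sF^{\delta-1}$. Continuing and using periodicity, we get an eigenobject $\sG\subset\sF$. By Lemma \ref{lift}, the sequence $\sG\to\sF\to\sF/\sG$ lifts to a short exact sequence of eigensheaves.

A nonzero eigensheaf is nonzero on the bounded locus in degree $\delta$, so this process can be repeated only finitely often. We obtain a finite filtration of $\sF$ by eigensheaves whose subquotients have simple $\delta$-components in $\widetilde D$. By Lemma \ref{lift}(1) and its dual, these components have no nonzero degenerate quotients or subobjects. So they are simple perverse sheaves. Thus $\sF^\delta$ has finite length and no degenerate constituents, and its subobjects are the same before and after passing to $\widetilde D$. We have just seen that all of them come from eigensheaves. \done{Proposition}

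\section{There is exactly one eigensheaf with Whittaker condition}\label{whittaker}

\begin{prop}\label{unique}
The category $\Eig^\psi_\sE$ has exactly one simple object $\sA$, and every object is a finite direct sum of copies of $\sA$.
\end{prop}
\pf {\em Existence.} Suppose that $T=0$ in rank $n$. Then $\Av^d_\sE[d]$ is exact. The complexes $\sP_L$ are translates of one another, so they lie in $\pD^{\leq a}$ for a fixed $a$. Hence $\Av^d_\sE\sP_L\in\pD^{\leq a+d}$. But by Proposition \ref{descent} it has nonzero cohomology in degree $2d+m_0$ for arbitrarily large $d$. So $T\neq0$, and Proposition \ref{top} gives a nonzero eigensheaf.

\smallskip
Now fix $\delta$. Choose $L$ such that the bounded locus in degree $\delta$ is good and $d=\delta-\sum\deg L_i\geq0$. Put $c(\sF)=c_L(\sF)[m_0]$.

{\em The functor $c$ is exact and faithful on $\Eig_\sE^\psi$.} Let $\sF$ be an eigensheaf. It is extended by zero from the good locus, so $\pi^*\sF^\delta[m]\in\pD^{\leq0}$. Locally $\Hom^\circ_n(L)$ is cut out by $h$ equations in an affine bundle of rank $m+h$ over $\cB_n$, for some $h$. Hence $\pi^*\sF^\delta[m]\in\pD^{\geq0}$ as well.

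By Proposition \ref{fourier}, $W_{(0,\dots,0,d)}\pi^*\sF[m]$ is perverse on $U^{(d)}$. Its stalk at a reduced divisor $\sum x_i$ is $c(\sF)\otimes\bigotimes\sE_{x_i}[d]$. So $c(\sF)$ lives in degree $0$, and $c$ is exact. If $c(\sF)=0$, then all $c_L(H_D\sF)$ vanish. Proposition \ref{fourier} then gives $\pi^*\sF=0$, and so $\sF=0$.

{\em The dual of $c$ is representable.} Let $\sK$ be the perverse sheaf of Proposition \ref{descent} for $\sE^\vee$ and the inverse Artin--Schreier sheaf. Moving the averaging functor to the other factor gives
$$\RG_c(\sF^\delta\otimes\sK)\cong c(\sF)\otimes\Sym^d\big(\RG_c(U,\sE\otimes\sE^\vee)[2]\big).$$
The last factor has one-dimensional $H^0$. So $\Hom(\sF^\delta,\bD\sK)\cong c(\sF)^\vee$, where $\Hom$ is taken on the good locus.

Let $\sA$ be a simple eigensheaf. Then $\sA^\delta$ is simple by Proposition \ref{heart}, and $c(\sA)\neq0$. Since $\bD\sK$ is irreducible or zero, we get $\sA^\delta\cong\bD\sK$ on the good locus and $\dim c(\sA)=1$. By Proposition \ref{heart} this determines $\sA$. For arbitrary $\sF$ we now have $\dim\Hom(\sF,\sA)=\dim c(\sF)$, which is the length of $\sF$. So $\sF$ is semisimple. \done{Proposition}

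\section{Eigensheaves on $\Bun_{n,S}$ are modules over $R_u$}\label{iwahori}

\subsection{Existence}
\begin{lemma}\label{exist}
There is $\sF_0\in\Eig_\sE$ with $\sF_0^{\Delta_0}\neq0$.
\end{lemma}
\pf Some $\GL_n^S$-translate of $\sA$ has nonzero direct image on $\cB_n/N^S$. Otherwise the convolution of $\sA$ with the Springer sheaf would vanish, whereas this sheaf contains a shift of the unit as a direct summand.

A nonzero complex on a torus has nonzero $\RG_c$ after twisting by a suitable Kummer sheaf \cite[Proposition 3.4.6]{GL}. So averaging over $(B/N)^S$ against a suitable Kummer sheaf $\chi$ gives a nonzero $\chi$-equivariant eigencomplex $\sF$. We claim that $\chi$ is trivial.

Fix $p\in S$ with parameter $t$, and let $\chi_1,\dots,\chi_n$ be the components of $\chi$ at $p$. View the flag at $p$ as a chain $V^i\subset V^{i+1}$ with $V^{i+n}=V^i(p)$. The Hecke stack extends properly over $p$ as the stack of inclusions of chains $V^\bullet\subset V'^\bullet$ of colength $1$. The maps $x_i:V^i/V^{i-1}\to V'^i/V'^{i-1}$ define a normal crossings divisor, and $x_1\cdots x_n=t$ up to a unit (compare \cite[\S3.3, \S4.1]{He}). Up to inverting $\chi$, the kernel of $H$ near $p$ is $\bigotimes x_i^*\chi_i[n-1]$.

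Let $Z$ be its complex of nearby cycles, an object of the $\chi$-twisted Hecke category. Consider a point where exactly the $x_i$ with $i\in\Sigma$ vanish. The stalk of $Z$ is the cohomology of a Kummer sheaf on the torus $\prod_{i\in\Sigma}x_i=t$. It vanishes unless the $\chi_i$ with $i\in\Sigma$ coincide, and then inertia acts by this common character. Decompose $Z=Z_1\oplus Z_2$, where $Z_1$ is the part with unipotent monodromy. Then $Z_1$ vanishes along $x_i=0$ whenever $\chi_i$ is nontrivial.

As in Lemma \ref{levels}(3), $\sF\star Z$ is the tensor product of $\sF$ with the nearby fibre of $\sE$. Since $\sE$ has unipotent ramification, $\sF\star Z_2=0$ and $\sF\star Z_1\cong\sF^{\oplus n}$. So every word in $Z_1,Z_2$ which contains $Z_2$ kills $\sF$.

The complex $Z^{\star n}$ consists of the nearby cycles of the kernel of $H^n$ on the diagonal. It therefore has an invertible direct summand supported at $V'^\bullet=V^\bullet(p)$, coming from $H_{\det}$. By the Krull--Schmidt theorem this is a summand of one of the words. It does not kill $\sF$, so that word is $Z_1^{\star n}$.

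But $V^\bullet\to V^\bullet(p)$ is zero on each $V^i/V^{i-1}$. So in any factorization into $n$ steps, $x_i$ vanishes for one of the steps. If $\chi_i$ were nontrivial, the stalk of $Z_1^{\star n}$ at this point would be zero. This proves the claim.

Thus $\sF$ is a nonzero eigencomplex on $\Bun_{n,S}$. It is not degenerate by Lemma \ref{lift}. The objects $\Delta_0\star j_{w!}$ generate $\cM$, and the $j_{w!}$ are invertible. So $(\sF\star j_{w!}^{-1})^{\Delta_0}\neq0$ for some $w$. Take for $\sF_0$ a suitable perverse cohomology sheaf of $\sF\star j_{w!}^{-1}$. \done{Lemma}

\subsection{The functor to modules}
Fix a degree $\delta$. For an eigencomplex $\sF$ on $\Bun_{n,S}$ and $M\in\cM$ put
$$h^i_\sF(M):=\Hom\big(\sA^\delta,\pH^i(\sF^M)^\delta\big).$$
By Proposition \ref{unique} this is a contravariant cohomological functor in $M$. Lemma \ref{levels}(3) gives isomorphisms $h^i_\sF(M\star Z_\rho)\cong h^i_\sF(M)\otimes\rho^\vee$, compatible with tensor products. So non-equivariant morphisms act as well, and we get pairings
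\begin{equation}\label{pairing}
h^0_\sF(M')\otimes_{\cO(\fg)}\Hom_{\Nt}(M,M')\longrightarrow h^0_\sF(M).
\end{equation}
The matrix entries of the tautological endomorphism are the coordinates on $\fg$. Hence $\cO(\fg)$ acts by evaluation at $u$. We obtain a functor
$$\Phi:\Eig_\sE\longrightarrow\mathrm{mod}\text{-}R_u,\qquad\Phi(\sF)=h^0_\sF(\cE).$$

\begin{lemma}\label{proj}
The functor $\Phi$ is exact and faithful. The underlying functor to vector spaces is represented by $\sP:=\pH^0(\sA\star\cE)$.
\end{lemma}
\pf Exactness follows from Lemma \ref{levels}(2). If $\Phi(\sF)=0$, then $\sF^{\cE\otimes\rho}=0$ for all $\rho$. The $\cE\otimes\rho$ generate $\cM$ as a thick subcategory. So $\sF$ is degenerate, and hence zero.

The functor $-\star\cE$ is right exact, being left adjoint to an exact functor. So $\Hom(\sP,\sF)=\Hom(\sA,\sF^\cE)=\Phi(\sF)$. Here Proposition \ref{heart} allows us to compute morphisms on one component, separately for the summands of $\cE$ of each degree. \done{Lemma}

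\begin{lemma}\label{free}
As a right module, $\Phi(\sP)\cong R_u$.
\end{lemma}
\pf Let $\sF_0$ be as in Lemma \ref{exist}. Then $\sF_0^{\Delta_0}\cong\sA^{\oplus a}$ with $a=\dim h^0_{\sF_0}(\cO)>0$.

The functor $\sF\mapsto\sF^{\Delta_0}\star\cE$ is convolution with an object $K\in\cH$, obtained by averaging $\cE$ over $I$. The adjunction of Lemma \ref{levels}(1), applied to kernels, characterizes it by $\Hom_\cH(K,K')=\Hom_\cM(\cE,\Delta_0\star K')$. So by (L3), $K$ is the pull-back of $\cO\boxtimes\cE$ to $\Nt\times^L_\fg\Nt$. Let $K^\vee$ be its dual in $\cH$, so that $-\star K^\vee$ is left adjoint to $-\star K$. By base change and adjunction,
$$M\star K\cong\cE\otimes\mu^*\mu_*M,\qquad M\star K^\vee\cong\mu^*\big((\mu_*\mathcal Hom(M,\cE))^\vee\big).$$

Put $M_0:=\cE\star K^\vee\cong\mu^*(R^\vee)$, where $R^\vee$ is the derived dual over $\cO(\fg)$. Since $(\sA\star\cE)^{\oplus a}\cong\sF_0\star K$, adjunction gives
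$$\Phi(\sP)^{\oplus a}\cong h^0_{\sF_0}(M_0),\qquad\Hom_{\Nt}(M_0,\cO)\cong\Hom_{\Nt}(\cE,\cE\otimes\mu^*\mu_*\cO).$$
The $Z_\rho$ are central, so $R$ acts on $M_0$ through $\cE$. Both isomorphisms are $R$-linear; for the first one this is the last assertion of Lemma \ref{levels}(3).

Now $\mu_*\cO$ is the structure sheaf of the nilpotent cone, which is a complete intersection defined by invariant functions. So $\mu^*\mu_*\cO$ is the sum of $\cO$ and of copies of $\cO[i]$ with $i>0$. Hence $\Hom_{\Nt}(M_0,\cO)\cong R$.

Choose a finite resolution $Q_\bullet\to R$ by finitely generated equivariant projective $\cO(\fg)$-modules. Then $M_0$ has a filtration with subquotients $\mu^*Q_i^\vee[-i]$, and each $\mu^*Q_i^\vee$ is a direct summand of some $\cO\otimes\rho$. On such summands both $h^\bullet_{\sF_0}$ and $\Hom^\bullet_{\Nt}(-,\cO)$ live in degree $0$, and (\ref{pairing}) with $M'=\cO$ is bijective. For both functors, the value in degree $0$ on $M_0$ is the cokernel of the map from the value on $\mu^*Q_1^\vee$ to the value on $\mu^*Q_0^\vee$. So (\ref{pairing}) is bijective for $M_0$ too, and
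$$\Phi(\sP)^{\oplus a}\cong h^0_{\sF_0}(\cO)\otimes_{\cO(\fg)}R\cong R_u^{\oplus a}.$$
The Krull--Schmidt theorem gives the lemma. \done{Lemma}

\noindent{\bf Proof of Theorem \ref{main}:} Part (1) is Proposition \ref{heart}. By Lemma \ref{proj}, $\sP$ is a projective generator of the finite length category $\Eig_\sE$. So $\Hom(\sP,-)$ is an equivalence onto the finite-dimensional right modules over $\End(\sP)$. By Yoneda's lemma, the action of $R_u$ on this functor comes from a homomorphism $R_u\to\End(\sP)$. By Lemma \ref{free}, $R_u$ acts faithfully on $\Phi(\sP)=\End(\sP)$, and the two algebras have the same dimension. So this homomorphism is bijective. The number of simple objects is given by Lemma \ref{count}. \done{Theorem}

\section{Indecomposable ramification and the Iwahori--Hecke operators}

We now prove Theorem \ref{steinberg}. By Theorem \ref{main} and Lemma \ref{count}, $\Eig_\sE$ is semisimple with a single simple object $\sA_\sE$.

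\smallskip
{\em Step 1. The action of $\cH$.} By Lemma \ref{exist} we have $\sA_\sE^{\Delta_0}\neq0$. So $(-)^{\Delta_0}$ kills no nonzero eigencomplex. For a finite simple reflection $s$ it kills $\sA_\sE\star\IC_s$, because $\Delta_0\star\IC_s=0$. Hence $\sA_\sE\star\IC_s=0$.

Elements of length $0$ act by automorphisms of $\Bun_{n,S}$ which commute with $H$. So they fix $\sA_\sE$. Every simple reflection is conjugate to a finite one by such an element, and therefore $\sA_\sE\star\IC_s=0$ for all $s$. If $sw<w$, then a shift of $\IC_w$ is a direct summand of $\IC_s\star\IC_w$, so $\sA_\sE\star\IC_w=0$. It also follows that $\sA_\sE\star j_{w!}\cong\sA_\sE$ for all $w$.

\smallskip
Recall from \cite[\S2.6]{He} that $H^{\underline\epsilon}$ integrates over the inclusions of chains $V'^\bullet\subset V^\bullet$ whose quotient $\cT^\bullet$ has lengths $\epsilon_i\in\{0,1\}$. Here $V'^\bullet$ is fixed, and so is $\cT^\bullet$ as a point of the stack $\overline{\Coh}{}^{\underline\epsilon}_{0,S}$ of parabolic torsion sheaves modulo scalar automorphisms. For support in $S$, the isomorphism class of $\cT^\bullet$ is determined by the set $\Sigma$ of those maps $\phi_i:\cT^i\to\cT^{i+1}$ which vanish, and its automorphism group is a torus. Fix $V'^\bullet$. Let $X_\Sigma$ be the variety of all $V^\bullet$ for which the $\phi_i$ in $\Sigma$ vanish, and let $X_\Sigma^\circ$ be the open part where no others do. The fibres of the correspondence are torsors under tori over the $X_\Sigma^\circ$.

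\smallskip
{\em Step 2. $H^{\underline\epsilon}\sA_\sE=0$ for $\underline0<\underline\epsilon<\underline1$.} At some $p\in S$ there is an index $a$ with $\epsilon_{a-1}=0$ and $\epsilon_a=1$. Let $i\geq a$ be the first index with $\phi_i\notin\Sigma$ or $\epsilon_{i+1}=0$. Then $\epsilon_i=1$, and $\phi_{i-1}=0$ on $X_\Sigma$. Hence $V^{i-1}=V'^i$. So $V^i$ can be moved freely between $V^{i-1}$ and $V^{i+1}$ without leaving $X_\Sigma$.

Thus $X_\Sigma$ is fibred in projective lines on which $\sA_\sE$ has no cohomology, by Step 1. By descending induction on $\Sigma$ we get $\RG_c(X_\Sigma^\circ,\sA_\sE)=0$. The same then holds on every torus torsor over $X_\Sigma^\circ$.

\smallskip
{\em Step 3. The operator $H^{\underline1}$.} Let $f$ be the map from the correspondence to $\Bun_{n,S}\times\overline{\Coh}{}^{\underline1}_{0,S}$, and put $\sK_\sE=f_!\sA_\sE[n]$. Over $U$ this is $\sA_\sE\boxtimes\sE[1]$. We have to show that $\sK_\sE$ is its middle extension.

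The boundary stratum indexed by $\Sigma$ has dimension $1-|\Sigma|$. The fibre of $f$ over it is a $\mathbb G_m^{|\Sigma|-1}$-torsor over $X_\Sigma^\circ$, which is an Iwahori orbit of dimension $n-|\Sigma|$. We know that $\sA_\sE\star j_{w!}\cong\sA_\sE$. So the restriction of $\sK_\sE$ to a point of this stratum has perverse degrees $\leq|\Sigma|-2$ on $\Bun_{n,S}$. Hence the restriction of $\sK_\sE$ to the boundary lies in $\pD^{\leq-1}$. The dual condition follows from the same estimate for $\sE^\vee$, once we know that $f_!\sA_\sE=f_*\sA_\sE$.

For this we reverse an argument of \cite[\S6.3]{He}. Let $\iota$ be the open embedding of $\Bun_{n,S}$ into the stack of parabolic coherent sheaves. The vector bundle of all extensions of $\cT^\bullet$ by $V'^\bullet$ maps smoothly to that stack \cite[Remark 6.3]{He}. For $\underline0<\underline\epsilon<\underline1$, the $*$-direct image of $\iota_*\sA_\sE$ along this vector bundle vanishes, by Step 2 for $\bD\sA_\sE=\sA_{\sE^\vee}$. By the contraction lemma \cite[Lemma 0.3]{He}, this direct image is the restriction to the zero section. So $\iota_*\sA_\sE$ vanishes at all sheaves whose torsion has such a degree $\underline\epsilon$.

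For $\underline\epsilon=\underline1$, the nonsplit extensions form a relative compactification of $f$. On its boundary the torsion is a proper nonzero subsheaf of $\cT^\bullet$. So the $!$- and $*$-extensions of $\sA_\sE$ to this compactification agree, and $f_!\sA_\sE=f_*\sA_\sE$.

This proves the formula for $H^{\underline1}$. The formula for $H^1_C$ follows by direct image to $C$, using the local calculation \cite[Corollary 4.5(2)]{He}. \done{Theorem}

\noindent{\bf Remark:} If $C$, the points of $S$ and $\sE$ are defined over $\mathbb F_q$, then uniqueness gives $\sA_\sE$ a Weil structure compatible with $\alpha$. By Step 1 its trace function is an eigenfunction of the Iwahori--Hecke algebra. For $n\leq3$, uniqueness also shows that $\sA_\sE$ is the sheaf constructed in \cite{He}.

\end{document}
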